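\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\GG{{\mathcal G}}
\def\Qbar{\overline{\mathbb Q}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

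\title[Asymptotic representations and volume]{Asymptotic representations, hyperbolic volume and rank stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider complex $n\times n$ matrices that satisfy the relations of a three-manifold group up to errors of rank $o(n)$. We show that they have a volume, and that its largest value is $v_3$ times the simplicial volume, for every compact oriented three-manifold with empty or toral boundary. This volume is not rigid. We deduce that the fundamental group of a closed oriented three-manifold with positive simplicial volume, in particular a hyperbolic one, is not stable in the rank metric. For cusped hyperbolic manifolds we also prove that, up to errors of small rank, large symmetric powers of the holonomy are algebraic deformations of representations with finite image.
\end{abstract}

\maketitle

\section{Introduction}

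Let $M$ be an oriented hyperbolic three-manifold of finite volume, and let $\rho_n\colon\pi_1(M)\to\SL_n(\CC)$ be the $(n-1)$-th symmetric power of a lift of its holonomy. The volume of $M$ can be read from $\rho_n$ in two ways. The first one is through torsion. Building on work of M\"uller~\cite{Mu} and of Menal-Ferrer and Porti~\cite{MP}, B\'enard, Dubois, Heusener and Porti~\cite{BDHP} proved that, on the unit circle, the logarithm of the modulus of the Alexander polynomial twisted by $\rho_n$ is asymptotic to $n^2\vol(M)/4\pi$.

The second one is through the Borel invariant of a representation, which for $\rho_n$ equals
$$
\kappa_n\vol(M),\qquad\text{where }\kappa_n=\frac{n^3-n}{6}.
$$
Bucher, Burger and Iozzi~\cite{BBI} proved that this is the largest possible value in dimension $n$. The two formulas are parallel, as the growth of the torsion is that of $(\kappa_{n+1}-\kappa_n)\vol(M)/2\pi$.

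These results need a hyperbolic structure on the whole manifold, and they do not relate $\rho_n$ to the other main source of twisted invariants, the representations with finite image. In this paper we let $n$ go to infinity and allow the relations of the group to fail on a subspace of dimension $o(n)$. We show that the leading term of the Borel invariant survives this operation, while its rigidity does not.

We start with a consequence whose statement involves no volume. Let $\Gamma=\langle S\mid R\rangle$ be a finite presentation and let $F(S)$ be the free group on $S$. An \emph{$\varepsilon$-representation} of $\Gamma$ is a homomorphism $\sigma\colon F(S)\to\GL_n(\CC)$ such that
$$
\rk(\sigma(r)-\Id)\le\varepsilon n\qquad\text{for every }r\in R.
$$
It is \emph{$\delta$-correctable} if there is a representation $\rho\colon\Gamma\to\GL_N(\CC)$, with $n\le N\le(1+\delta)n$, such that
$$
\rk\big(\rho(s)-\sigma(s)\oplus\Id_{N-n}\big)\le\delta n\qquad\text{for every }s\in S.
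$$
The group $\Gamma$ is \emph{rank stable} if for every $\delta>0$ there is $\varepsilon>0$ such that all $\varepsilon$-representations, of any dimension, are $\delta$-correctable. We allow $N>n$, so this is the flexible version of stability, which is the harder one to disprove.

\begin{theorem}\label{thm:hyperbolic}
The fundamental group of a closed, orientable, hyperbolic three-manifold is not rank stable.
\end{theorem}

Approximation of groups in the rank metric was introduced by Arzhantseva and P\u aunescu~\cite{AP}. Elek and Grabowski~\cite{EG} proved that almost commuting unitary matrices are close to commuting ones, and that a solvable group of Abels is not stable; see also~\cite{BBG}. For the operator norm, the obstructions to stability that go back to Kazhdan~\cite{Ka} and Voiculescu~\cite{Vo} lie in cohomology of even degree. The obstruction in Theorem~\ref{thm:hyperbolic} lies in degree three, and it applies to homology spheres as well. To our knowledge, the theorem was not known for any hyperbolic three-manifold.

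To state the general results, we fix a non-principal ultrafilter $\omega$ on the natural numbers. For a sequence of integers $n_k\to\infty$, set
$$
\GG=\GG(n_k)=\Big(\prod_k\GL_{n_k}(\CC)\Big)\Big/\Big\{(g_k)\ \Big|\ \lim_\omega\frac{\rk(g_k-\Id)}{n_k}=0\Big\}.
$$

\begin{definition}
An \emph{asymptotic representation} of a group $\Gamma$ is a homomorphism $\sigma\colon\Gamma\to\GG(n_k)$, for some sequence $n_k\to\infty$.
\end{definition}

From now on $M$ denotes a compact, connected, oriented three-manifold whose boundary is a union of tori, possibly empty. We identify a cusped hyperbolic manifold with its compact core. In Section~\ref{sec:volume} we associate to each asymptotic representation $\sigma$ of $\pi_1(M)$ a real number $\Vol_M(\sigma)$. When $\sigma$ is given by a sequence of representations, $\Vol_M(\sigma)$ is the limit of their Borel invariants divided by $\kappa_{n_k}$. We write $\|M\|$ for the simplicial volume, relative to the boundary, and $v_3$ for the volume of the regular ideal tetrahedron.

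\begin{theorem}\label{thm:range}
The volumes of the asymptotic representations of $\pi_1(M)$ form exactly the interval
$$
\big[-v_3\|M\|,\ v_3\|M\|\,\big].
$$
\end{theorem}

For comparison, Derbez, Liu and Wang~\cite{DLW} showed that a closed manifold with $\|M\|>0$ has a finite covering with a representation in $\PSL_2(\CC)$ of nonzero volume, and that in general the covering is needed.

The group $\Aut(\CC/\Qbar)$ of field automorphisms of $\CC$ that fix the algebraic numbers acts on matrices, entry by entry. It preserves the rank, hence it acts on $\GG$. When $M$ is closed, this action preserves the Borel invariant of every representation. Theorem~\ref{thm:hyperbolic} is contained in our main result:

\begin{theorem}\label{thm:main}
Assume that $M$ is closed and that $\|M\|>0$. Then:
\begin{enumerate}[(a)]
\item There exist an asymptotic representation $\sigma$ of $\pi_1(M)$ and $\iota\in\Aut(\CC/\Qbar)$ such that
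$$
\Vol_M(\iota\circ\sigma)\neq\Vol_M(\sigma).
$$
\item The group $\pi_1(M)$ is not rank stable.
\end{enumerate}
\end{theorem}

The proof also gives:

\begin{corollary}\label{cor:lattices}
No cocompact lattice in $\PSL_2(\CC)$ is rank stable. In every dimension $d\ge3$ there are closed hyperbolic manifolds whose fundamental group is not rank stable.
\end{corollary}

Next we turn to representations with finite image. Let $M$ be a cusped hyperbolic manifold. We fix a presentation of $\pi_1(M)$ whose two-complex is aspherical, for instance one obtained from a spine of $M$. The $\varepsilon$-representations of dimension $N$ form an algebraic subset of $\GL_N(\CC)^S$.

\begin{theorem}\label{thm:deformation}
Let $M$ be a cusped hyperbolic manifold. For every $\varepsilon>0$ there exist a finite quotient $G$ of $\pi_1(M)$, a constant $c$, and infinitely many $n$ with the following property. There is an irreducible variety $Y$ of $\varepsilon$-representations such that:
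\begin{enumerate}[(a)]
\item $Y$ contains $\rho_n\oplus\tau$, for a representation $\tau$ of $G$ of dimension at most $c$;
\item $Y$ contains a multiple $\lambda$ of the regular representation of $G$;
\item the unitary points of any Euclidean neighborhood of $\lambda$ in $Y$ are Zariski dense in $Y$.
\end{enumerate}
\end{theorem}

This is an asymptotic counterpart of a problem of Chinburg, Reid and Stover~\cite{CRS} about $\operatorname{SU}(2)$-characters on the canonical component. It implies that the volume can be recovered from small perturbations of permutation matrices:

\begin{corollary}\label{cor:unitary}
Let $M$ be a cusped hyperbolic manifold. There exist $\iota\in\Aut(\CC/\Qbar)$ and unitary $\frac1k$-representations $\sigma_k$ of $\pi_1(M)$, within $\frac1k$ of permutation representations in the operator norm on the generators, such that $\sigma=(\sigma_k)$ satisfies
$$
\Vol_M(\iota\circ\sigma)=\vol(M).
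$$
\end{corollary}

\begin{remark}
Our results concern the Borel invariant, and they give no new asymptotics for the torsion itself. Theorem~\ref{thm:main} needs $M$ to be closed, and we do not decide whether hyperbolic knot groups are rank stable. Conversely, the proof of Theorem~\ref{thm:deformation} needs cusps.
\end{remark}

\subsection*{Summary of the proof}
The Borel cocycle of four flags in $\CC^n$ is a sum of $O(n^3)$ volumes of ideal tetrahedra. We show that at most $3kn^2$ of them are nonzero when two of the flags differ by a perturbation of rank $k$. Thus the normalized cocycle is Lipschitz for the rank metric, and it defines a bounded class on $\GG$.

On a torus, symmetric powers of the holonomy, symmetric powers of its generic deformations, and regular representations of large finite quotients all become conjugate in $\GG$. This allows us to glue representations of the geometric pieces of $M$ that do not agree on the boundary, and gives Theorem~\ref{thm:range}. It also allows us to deform one hyperbolic piece while the others stay fixed. The volume changes along the deformation, although its generic points are all conjugate under $\Aut(\CC/\Qbar)$. We transfer this to closed hyperbolic manifolds with Sun's virtual domination theorem~\cite{Sun}.

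For Theorem~\ref{thm:deformation}, we observe that $\rho_n$ is congruent modulo $p$ to a representation with finite image when $p$ divides $n$. Errors of small rank kill the obstructions to deforming this congruence, so both representations lie in one $p$-adic polydisc.

\subsection*{Organization of the paper}
Section~\ref{sec:Borel} contains the estimate for the Borel cocycle, and Section~\ref{sec:volume} the definition and the formal properties of the volume. Section~\ref{sec:gluing} deals with tori and proves Theorem~\ref{thm:range}. Theorem~\ref{thm:main} and Corollary~\ref{cor:lattices} are proved in Section~\ref{sec:stability}. Section~\ref{sec:deformation}, which does not use Sections~\ref{sec:gluing} and~\ref{sec:stability}, proves Theorem~\ref{thm:deformation} and Corollary~\ref{cor:unitary}. Appendix~\ref{app} collects what we need about bounded cohomology.

\section{The Borel cocycle and the rank metric}\label{sec:Borel}

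In this section we recall the cocycle of Bucher, Burger and Iozzi, which extends a construction of Goncharov to arbitrary flags, and we estimate its variation under perturbations of small rank.

\subsection{The cocycle}
Given a vector space $W$ spanned by four vectors $w_0,\dots,w_3$, define $\vol[W;w_0,\dots,w_3]$ as follows. If $\dim W=2$ and the $w_i$ span four distinct lines, it is the signed volume of the ideal tetrahedron with these vertices in $\mathbb P(W)\cong\partial\mathbb H^3$. Otherwise it is zero.

Let $F_0,\dots,F_3$ be complete flags in $\CC^n$. Write $F_i^j$ for the subspace of dimension $j$ of $F_i$, and choose bases such that $F_i^j=\langle v_i^1,\dots,v_i^j\rangle$. Then set
\begin{equation}\label{eq:B}
B_n(F_0,\dots,F_3)=\sum_{j_0,\dots,j_3=0}^{n-1}
\vol\left[\frac{F_0^{j_0+1}+\dots+F_3^{j_3+1}}{F_0^{j_0}+\dots+F_3^{j_3}};\ v_0^{j_0+1},\dots,v_3^{j_3+1}\right].
\end{equation}

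\begin{theorem}[Bucher--Burger--Iozzi \cite{BBI}]\label{thm:BBI}
The function $B_n$ is Borel measurable, $\GL_n(\CC)$-invariant and alternating, and it satisfies the cocycle identity on all $5$-tuples of flags. Moreover $|B_n|\le\kappa_nv_3$, and the pullback of $B_n$ by the Veronese map, which is a $\Sym^{n-1}$-equivariant map from $\mathbb P(\CC^2)$ to the flag variety, equals $\kappa_nB_2$.
\end{theorem}

For flags $F$ in $\CC^n$ and $F'$ in $\CC^m$, let $F\oplus F'$ be the flag in $\CC^{n+m}$ that consists of the spaces $F^j$ followed by the spaces $\CC^n\oplus F'^{\,j}$.

\begin{lemma}\label{lem:sum}
We have
$$
B_{n+m}(F_0\oplus F_0',\dots,F_3\oplus F_3')=B_n(F_0,\dots,F_3)+B_m(F_0',\dots,F_3').
$$
\end{lemma}

\begin{proof}
The terms of~\eqref{eq:B} with all $j_i<n$ give $B_n$, and those with all $j_i\ge n$ give $B_m$. In any other term the denominator contains $\CC^n$ and one of the four vectors lies in $\CC^n$, so the term is zero.
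\end{proof}

\subsection{Perturbations of small rank}

\begin{lemma}\label{lem:count}
Let $g\in\GL_n(\CC)$ and $k=\rk(g-\Id)$. For any flags $F_0,F_2,F_3$,
$$
|B_n(F_0,gF_0,F_2,F_3)|\le3v_3\,k\,n^2 .
$$
\end{lemma}

\begin{proof}
As $B_n$ is alternating, we may assume $k\ge1$. Set $F_1=gF_0$. We count the nonzero terms of~\eqref{eq:B}.

First we bound the number of pairs $(j_0,j_1)$ that occur. Since $F_0^j\subset F_1^j+\operatorname{im}(g-\Id)$, for fixed $j_1$ the nondecreasing function
$$
d(j)=\dim(F_0^j+F_1^{j_1}),\qquad 0\le j\le j_1,
$$
takes values between $j_1$ and $j_1+k$. In a nonzero term $v_0^{j_0+1}\notin F_0^{j_0}+F_1^{j_1}$. If $j_0<j_1$ this means that $d(j_0+1)>d(j_0)$, which happens for at most $k$ values of $j_0$. So there are at most $kn$ pairs with $j_0<j_1$. The same holds for $j_1<j_0$, because $\rk(g^{-1}-\Id)=k$. Including the diagonal, there are at most $(2k+1)n\le3kn$ pairs.

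Next fix $j_0,j_1,j_2$ and set $S_j=F_0^{j_0}+F_1^{j_1}+F_2^{j_2}+F_3^j$. If the term with last index $j_3$ is nonzero, then modulo $S_{j_3}$ the vectors $v_0^{j_0+1}$ and $v_1^{j_1+1}$ are independent, and $v_3^{j_3+1}$ is a nonzero combination of them. Hence they are dependent modulo $S_{j_3+1}$. As the $S_j$ increase, this determines $j_3$.

Therefore there are at most $3kn\cdot n$ nonzero terms, each one bounded by $v_3$.
\end{proof}

\begin{proposition}\label{prop:Lipschitz}
If one of the four flags is replaced by its image under $g$, then $B_n(F_0,\dots,F_3)$ changes by at most $9v_3\,n^2\rk(g-\Id)$.
\end{proposition}

\begin{proof}
We may assume that the flag is $F_0$. The cocycle identity for $(F_0,gF_0,F_1,F_2,F_3)$ expresses the change as a sum of three terms $\pm B_n(F_0,gF_0,F_i,F_j)$. Apply Lemma~\ref{lem:count}.
\end{proof}

\subsection{The volume class of $\GG$}
Let $n\ge2$ and let $\mu$ be a probability measure on the flag variety of $\CC^n$. Define
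$$
\beta_\mu(g_0,\dots,g_3)=\frac1{\kappa_n}B_n(g_0\mu,\dots,g_3\mu),\qquad g_i\in\GL_n(\CC),
$$
where a measure in an argument of $B_n$ means integration in that variable. This is a homogeneous cocycle on $\GL_n(\CC)$, bounded by $v_3$.

Two choices will be useful: Dirac measures, and the $\operatorname{U}(n)$-invariant measure $\nu_n$. The cocycle $\beta_{\nu_n}$ is continuous, because $g\nu_n$ depends continuously on $g$ in total variation. It vanishes on $\operatorname{U}(n)$, because $B_n$ is alternating.

\begin{proposition}\label{prop:class}
For any sequence of probability measures $\mu_k$ on the flag varieties of $\CC^{n_k}$, the function $\lim_\omega\beta_{\mu_k}$ descends to a cocycle on $\GG(n_k)$. Its class
$$
\beta\in H^3_b(\GG(n_k);\RR)
$$
does not depend on the $\mu_k$, and it has norm at most $v_3$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Lipschitz}, replacing $g_i$ by $g_i'$ changes $\beta_\mu$ by at most
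$$
\frac{9v_3\,n^2}{\kappa_n}\rk(g_i'-g_i)\le72v_3\,\frac{\rk(g_i'-g_i)}{n}.
$$
So the limit descends to $\GG$. For a second measure $\mu'$, the cocycle identity shows that $\beta_{\mu'}-\beta_\mu$ is, up to sign, the coboundary of
$$
(g_0,g_1,g_2)\mapsto\frac1{\kappa_n}\sum_{i=0}^2(-1)^iB_n(g_0\mu,\dots,g_i\mu,g_i\mu',\dots,g_2\mu').
$$
This cochain is bounded by $3v_3$, and its limit descends to $\GG$ for the same reason.
\end{proof}

\section{The volume of an asymptotic representation}\label{sec:volume}

A class $c\in H^3_b(\pi_1(M);\RR)$ can be evaluated on the fundamental class even when $M$ has boundary, because tori have amenable fundamental group. We denote the result by $\langle c,[M]\rangle$; see Appendix~\ref{app}.

\subsection{Representations}
The \emph{Borel invariant} of $\rho\colon\pi_1(M)\to\GL_n(\CC)$ is
$$
\mathcal B(\rho)=\kappa_n\langle\rho^*\beta_\mu,[M]\rangle .
$$
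It does not depend on $\mu$, by the proof of Proposition~\ref{prop:class}. When $n=2$ we write $\vol(\rho)$ instead. Orientations are chosen so that a lift of the holonomy has $\vol(\rho)=\vol(M)$. We use three known facts.

\begin{theorem}\label{thm:known}
\begin{enumerate}[(a)]
\item The function $\mathcal B$ is continuous on $\Hom(\pi_1(M),\GL_n(\CC))$.
\item If $M$ is hyperbolic and $\rho\colon\pi_1(M)\to\SL_2(\CC)$, then $\vol(\rho)<\vol(M)$ unless $\rho$ is conjugate to a lift of the holonomy.
\item If $M$ is closed, then $\mathcal B$ is constant on each irreducible component of $\Hom(\pi_1(M),\GL_n(\CC))$.
\end{enumerate}
\end{theorem}

Assertion (a) follows from the continuity of $\beta_{\nu_n}$ and Lemma~\ref{lem:app}(c). Assertion (b) is volume rigidity; it is the case $n=2$ of~\cite[Theorem~1]{BBI}. For (c), the continuous cocycle $\beta_{\nu_n}$ represents a multiple of the Borel class, which spans the third continuous cohomology of $\GL_n(\CC)$. Thus $\mathcal B(\rho)$ is a fixed multiple of the imaginary part of the second Cheeger--Simons invariant of the flat bundle of $\rho$~\cite{DHZ}, and this invariant is constant in families of flat bundles~\cite{CS}.

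\begin{corollary}\label{cor:rigid}
If $M$ is closed, then $\mathcal B(\iota\circ\rho)=\mathcal B(\rho)$ for every representation $\rho$ and every $\iota\in\Aut(\CC/\Qbar)$.
\end{corollary}

\begin{proof}
The variety of representations is defined over $\QQ$. Its irreducible components are defined over $\Qbar$, so $\iota$ preserves each of them.
\end{proof}

\subsection{Asymptotic representations}

\begin{definition}
The \emph{volume} of $\sigma\colon\pi_1(M)\to\GG$ is
$$
\Vol_M(\sigma)=\langle\sigma^*\beta,[M]\rangle .
$$
\end{definition}

\begin{lemma}\label{lem:properties}
\begin{enumerate}[(a)]
\item The volume is invariant under conjugation in $\GG$, it changes sign under complex conjugation, and $|\Vol_M(\sigma)|\le v_3\|M\|$.
\item If $\sigma$ is given by representations $\sigma_k$ of dimension $n_k$, then $\Vol_M(\sigma)=\lim_\omega\mathcal B(\sigma_k)/\kappa_{n_k}$.
\item If $\sigma_k=\Sym^{n_k-1}\circ\rho$, with $\rho\colon\pi_1(M)\to\SL_2(\CC)$, then $\Vol_M(\sigma)=\vol(\rho)$. If the $\sigma_k$ are unitary, then $\Vol_M(\sigma)=0$.
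\item Let $\sigma$ and $\sigma'$ have dimensions $n_k$ and $m_k$, and set $\theta=\lim_\omega n_k/(n_k+m_k)$. Then
$$
\Vol_M(\sigma\oplus\sigma')=\theta^3\Vol_M(\sigma)+(1-\theta)^3\Vol_M(\sigma').
$$
Adding a summand of any dimension $m_k\ge0$ with $\lim_\omega m_k/n_k=0$ does not change the volume.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Inner automorphisms act trivially on bounded cohomology. Complex conjugation changes the sign of every term of~\eqref{eq:B}. The bound follows from Proposition~\ref{prop:class} and Lemma~\ref{lem:app}(a).

(b) This is Lemma~\ref{lem:app}(c).

(c) For the first assertion take $\mu_k$ to be the Dirac measure at the Veronese flag of a fixed point of $\mathbb P(\CC^2)$, and use Theorem~\ref{thm:BBI}. For the second one take $\mu_k=\nu_{n_k}$.

(d) Take Dirac measures at flags of the form $F\oplus F'$, and use Lemma~\ref{lem:sum} and the bound $|B_m|\le\kappa_mv_3$.
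\end{proof}

\section{Gluing along tori}\label{sec:gluing}

Here we show that the representations of $\ZZ^2$ that appear on the boundaries of the geometric pieces are all conjugate in $\GG$, and we deduce Theorem~\ref{thm:range}. Throughout the section the dimensions are $n_k=k$.

\subsection{Regular sequences}
Let $\mathcal P_m\subset\CC[x,y]$ be the span of the $m^2$ monomials $x^iy^j$ with $0\le i,j<m$.

\begin{definition}
A sequence of commuting pairs $(A_k,C_k)$ in $\GL_k(\CC)$ is \emph{regular} if, for every $m$,
$$
\max_{0\neq P\in\mathcal P_m}\dim\ker P(A_k,C_k)=o(k).
$$
A sequence of representations of $\ZZ^2$ is regular if the images of every basis form a regular sequence.
\end{definition}

The next lemma is an instance of the tiling principle for amenable algebras, which goes back to Elek~\cite{El}. Its first step is the usual argument on locally linearly dependent operators~\cite{BS}.

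\begin{lemma}\label{lem:conjugate}
Any two regular sequences of representations of $\ZZ^2$ define conjugate homomorphisms $\ZZ^2\to\GG$.
\end{lemma}

\begin{proof}
Fix a basis of $\ZZ^2$ and an integer $m$. Let $(A,C)=(A_k,C_k)$ belong to a regular sequence, and let $e=o(k)$ bound the dimension of $\ker P(A,C)$ for all nonzero $P\in\mathcal P_m$.

We claim that, if $U\subset\CC^k$ has codimension at least $e+m^2$, then there is $v\in\CC^k$ such that the map
$$
\phi_v\colon\mathcal P_m\to\CC^k/U,\qquad P\mapsto P(A,C)v,
$$
is injective. Choose $v$ so that $\phi_v$ has maximal rank, and suppose that $\phi_v(P)=0$ with $P\neq0$. For every $w$ we have $\phi_w(P)\in\operatorname{im}\phi_v$. Indeed, otherwise $\phi_{v+tw}$ would have larger rank for small $t\neq0$, as $\phi_{v+tw}(P)=t\phi_w(P)$. Hence
$$
\rk P(A,C)\le\dim U+m^2-1<k-e,
$$
contrary to the choice of $e$. This proves the claim.

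Applying the claim repeatedly, we find $v_1,\dots,v_q$ such that the $qm^2$ vectors $A^iC^jv_l$, with $0\le i,j<m$, are independent, and $qm^2>k-e-m^2$. Do the same for the pair $(A',C')$ of the second sequence. After discarding vectors we may assume that $q$ is the same for both, and still $qm^2=k-o(k)$. Let $T\in\GL_k(\CC)$ map each $A^iC^jv_l$ to $A'^iC'^jv_l'$. Then $TA-A'T$ vanishes on those vectors with $i<m-1$, and $TC-C'T$ on those with $j<m-1$. So both have rank at most
$$
k-qm(m-1)=\frac km+o(k).
$$
Letting $m$ tend to infinity slowly with $k$, we obtain a conjugating element of $\GG$.
\end{proof}

\subsection{Examples of regular sequences}
Let $N$ be a cusped hyperbolic manifold, and let $\rho_0\colon\pi_1(N)\to\SL_2(\CC)$ be a lift of its holonomy. The traces of $\rho_0$ are algebraic. By Thurston~\cite{Th}, $\rho_0$ lies in an irreducible component $\mathcal R_0$ of $\Hom(\pi_1(N),\SL_2(\CC))$ on which some trace function is not constant. A point of $\mathcal R_0$ is called \emph{generic} if it lies in no proper subvariety defined over $\Qbar$.

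\begin{lemma}\label{lem:symregular}
If $\rho$ is either $\rho_0$ or a generic point of $\mathcal R_0$, then the sequence $\Sym^{k-1}\circ\rho$ is regular on every boundary torus of $N$.
\end{lemma}

\begin{proof}
Fix a basis of the peripheral group and an integer $m$. We show that the kernels have dimension less than $m^2$.

For $\rho_0$ we have $A_k=\pm\exp(aE)$ and $C_k=\pm\exp(bE)$, where $E$ is a nilpotent matrix with a single Jordan block and $a/b\notin\RR$. If $P=\sum p_{ij}x^iy^j$, then $P(A_k,C_k)=f(E)$, with
$$
f(z)=\sum_{0\le i,j<m}\pm p_{ij}\,e^{(ia+jb)z}.
$$
The $m^2$ frequencies are distinct. By the Vandermonde determinant, $f$ vanishes at $0$ to order less than $m^2$ when $P\neq0$. This order bounds $\dim\ker f(E)$.

Now fix $k$ as well. The pairs $(\rho,[P])\in\mathcal R_0\times\mathbb P(\mathcal P_m)$ for which the kernel has dimension at least $m^2$ form a closed subset defined over $\Qbar$. Its projection to $\mathcal R_0$ is closed, because $\mathbb P(\mathcal P_m)$ is complete. It does not contain $\rho_0$, so it contains no generic point.
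\end{proof}

\begin{lemma}\label{lem:permregular}
A finitely generated residually finite group $\Gamma$ has permutation representations $\lambda_k\colon\Gamma\to\GL_k(\CC)$ that form a regular sequence on every subgroup isomorphic to $\ZZ^2$.
\end{lemma}

\begin{proof}
Choose nested normal subgroups $\Gamma_k$ of finite index with trivial intersection. Repeating terms, we may assume that the index is $o(k)$. Let $\lambda_k$ be a sum of copies of the regular representation of $\Gamma/\Gamma_k$ and of a trivial representation of dimension $o(k)$.

Apart from this last summand, the restriction to $\ZZ^2$ is a sum of copies of $\CC[\ZZ^2/\Lambda_k]$, where $\Lambda_k=\ZZ^2\cap\Gamma_k$. The open Voronoi cell $D$ of $\Lambda_k$ at the origin is convex, has area $[\ZZ^2:\Lambda_k]$, and contains a centered disc of radius $r_k\to\infty$. Set
$$
D'=\{u\in\ZZ^2\mid u+[0,m]^2\subset D\}.
$$
The unit squares $u+[0,1]^2$, $u\in D'$, cover $(1-2m/r_k)D$, so $|D'|\ge(1-o(1))[\ZZ^2:\Lambda_k]$. The ring $\CC[\ZZ^2]$ is a domain and $D\cap\ZZ^2$ injects into $\ZZ^2/\Lambda_k$. Hence every nonzero $P\in\mathcal P_m$ acts injectively on the span of $D'$, and the lemma follows.
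\end{proof}

\subsection{Proof of Theorem~\ref{thm:range}}
By geometrization, we can cut $M$ along spheres, cap off with balls, and cut along incompressible tori, so that each piece is hyperbolic or Seifert fibered. Let $N_1,\dots,N_l$ be the hyperbolic pieces. By the theorem of Gromov, Thurston and Soma~\cite{Gr,Th,So},
\begin{equation}\label{eq:Soma}
v_3\|M\|=\vol(N_1)+\dots+\vol(N_l).
\end{equation}

\begin{proposition}\label{prop:gluing}
For each $i$, let $\varrho_i\colon\pi_1(N_i)\to\SL_2(\CC)$ be either a lift of the holonomy or, if $N_i$ has cusps, a generic point of its component $\mathcal R_0$. Then there is an asymptotic representation $\sigma$ of $\pi_1(M)$ such that, for every $\iota\in\Aut(\CC/\Qbar)$,
$$
\Vol_M(\iota\circ\sigma)=\sum_{i=1}^l\vol(\iota\circ\varrho_i).
$$
\end{proposition}

\begin{proof}
On $\pi_1(N_i)$ take the sequence $\Sym^{k-1}\circ\varrho_i$. The groups of the Seifert pieces are residually finite~\cite{He}, and on them we take the sequences of Lemma~\ref{lem:permregular}. By Lemmas~\ref{lem:conjugate}, \ref{lem:symregular} and~\ref{lem:permregular}, the two homomorphisms to $\GG$ obtained on each torus of the decomposition are conjugate.

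The group $\pi_1(M)$ is the fundamental group of a graph of groups whose vertices are the pieces. Conjugate the homomorphisms of the vertex groups so that they agree along a maximal tree, and send each remaining stable letter to a conjugating element. We get $\sigma\colon\pi_1(M)\to\GG$ whose restriction to each piece is conjugate to the given one.

The restriction of $\iota\circ\sigma$ to $\pi_1(N_i)$ is then conjugate to the sequence $\Sym^{k-1}\circ(\iota\circ\varrho_i)$. Its restriction to a Seifert piece is conjugate to a sequence of permutation representations, which are unitary. The formula follows from Lemma~\ref{lem:app}(b) and Lemma~\ref{lem:properties}(a) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
All volumes lie in the interval, by Lemma~\ref{lem:properties}(a). Proposition~\ref{prop:gluing} for the lifts of the holonomies and $\iota=\Id$, together with~\eqref{eq:Soma}, gives $\sigma$ with volume $v_3\|M\|$. Adding trivial representations multiplies this volume by $\theta^3$ for any prescribed $\theta\in[0,1]$, by Lemma~\ref{lem:properties}(d). Complex conjugation gives the negative values.
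\end{proof}

\section{Field automorphisms and instability}\label{sec:stability}

We first explain why assertion (a) of Theorem~\ref{thm:main} implies assertion (b). Then we prove (a), treating separately the cusped and the closed hyperbolic pieces.

\subsection{The obstruction}

\begin{proposition}\label{prop:obstruction}
Let $\Gamma$ be a finitely presented group, $M$ a closed manifold and $f\colon\pi_1(M)\to\Gamma$ a homomorphism. If $\Gamma$ is rank stable, then
$$
\Vol_M(\iota\circ\sigma\circ f)=\Vol_M(\sigma\circ f)
$$
for every asymptotic representation $\sigma$ of $\Gamma$ and every $\iota\in\Aut(\CC/\Qbar)$.
\end{proposition}

\begin{proof}
Lift the images of the generators to get $\sigma_k\colon F(S)\to\GL_{n_k}(\CC)$. These are $\varepsilon_k$-representations with $\lim_\omega\varepsilon_k=0$. Let $\delta_k\le1$ be the infimum of the $\delta$ for which $\sigma_k$ is $\delta$-correctable. By stability, $\lim_\omega\delta_k=0$.

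Hence there are representations $\varrho_k\colon\Gamma\to\GL_{N_k}(\CC)$, with $\lim_\omega N_k/n_k=1$, such that $(\varrho_k)$ and $\sigma\oplus\Id$ are the same homomorphism to $\GG(N_k)$. Since $\iota$ preserves ranks, $(\iota\circ\varrho_k)$ and $(\iota\circ\sigma)\oplus\Id$ also coincide. By Lemma~\ref{lem:properties}(b) and (d), and Corollary~\ref{cor:rigid},
\[
\Vol_M(\iota\circ\sigma\circ f)=\lim_\omega\frac{\mathcal B(\iota\circ\varrho_k\circ f)}{\kappa_{N_k}}
=\lim_\omega\frac{\mathcal B(\varrho_k\circ f)}{\kappa_{N_k}}=\Vol_M(\sigma\circ f).\qedhere
\]
\end{proof}

\subsection{Manifolds with a cusped piece}

\begin{lemma}\label{lem:mixed}
Theorem~\ref{thm:main}(a) holds if some hyperbolic piece of $M$ has cusps.
\end{lemma}

\begin{proof}
Let $N_1$ be such a piece, with its component $\mathcal R_0$. By Baire's theorem, generic points are dense in $\mathcal R_0$ for the Euclidean topology. Choose one of them, $\varrho$. It has a transcendental trace, so it is not conjugate to a lift of the holonomy. Thus $\vol(\varrho)<\vol(N_1)$, by Theorem~\ref{thm:known}(b). By continuity, a generic point $\varrho'$ close enough to $\rho_0$ satisfies
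$$
\vol(\varrho')>\vol(\varrho).
$$
Evaluation at $\varrho$ and evaluation at $\varrho'$ are two embeddings of the function field $\Qbar(\mathcal R_0)$ in $\CC$. Any isomorphism between countable subfields of $\CC$ extends to an automorphism of $\CC$. Hence there is $\iota\in\Aut(\CC/\Qbar)$ with $\iota\circ\varrho=\varrho'$.

Apply Proposition~\ref{prop:gluing} with $\varrho_1=\varrho$ and, for $i>1$, with lifts of the holonomies whose entries are algebraic. Those are fixed by $\iota$, so
\[
\Vol_M(\iota\circ\sigma)-\Vol_M(\sigma)=\vol(\varrho')-\vol(\varrho)\neq0.\qedhere
\]
\end{proof}

\subsection{Closed hyperbolic manifolds}
A closed hyperbolic manifold has no essential tori. We bring them in through the following result.

\begin{theorem}[Sun \cite{Sun}]\label{thm:Sun}
Let $M$ and $N$ be closed oriented three-manifolds, with $M$ hyperbolic. Then some finite covering of $M$ admits a map of nonzero degree to $N$.
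\end{theorem}

\begin{lemma}\label{lem:lattice}
Let $\Gamma$ be a cocompact lattice in $\PSL_2(\CC)$. There exist a torsion-free subgroup $\pi_1(M')\subset\Gamma$ of finite index, an asymptotic representation $\sigma$ of $\Gamma$, and $\iota\in\Aut(\CC/\Qbar)$, such that
$$
\Vol_{M'}\big(\iota\circ\sigma|_{\pi_1(M')}\big)\neq\Vol_{M'}\big(\sigma|_{\pi_1(M')}\big).
$$
\end{lemma}

\begin{proof}
Let $N$ be the double of the figure-eight knot exterior, and let $\sigma_N$ and $\iota$ be given for $N$ by Lemma~\ref{lem:mixed}. By Selberg's lemma and Theorem~\ref{thm:Sun}, there is a torsion-free subgroup $\pi_1(M')\subset\Gamma$ of finite index $d$ with a map $h\colon M'\to N$ of nonzero degree. Passing to a further covering, we may assume that this subgroup is normal. Set $\sigma'=\sigma_N\circ h_*$, so that $\Vol_{M'}(\sigma')=\deg(h)\Vol_N(\sigma_N)$.

We let $\sigma$ be induced from $\sigma'$. Namely, choose coset representatives $g_1,\dots,g_d$. For $\gamma\in\Gamma$ write $\gamma g_j=g_{\pi(j)}\gamma_j$ with $\gamma_j\in\pi_1(M')$. Then $\sigma(\gamma)\in\GG(dk)$ is the block permutation matrix with the block $\sigma'(\gamma_j)$ in position $(\pi(j),j)$. This is a homomorphism, and the construction commutes with $\iota$.

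The restriction of $\sigma$ to $\pi_1(M')$ is the direct sum of the $d$ asymptotic representations $\gamma\mapsto\sigma'(g_j^{-1}\gamma g_j)$. Each $g_j$ acts on $M'$ as an orientation preserving isometry, so they all have the same volume as $\sigma'$. By Lemma~\ref{lem:properties}(d),
$$
\Vol_{M'}\big(\sigma|_{\pi_1(M')}\big)=d\cdot\frac1{d^3}\Vol_{M'}(\sigma')=\frac{\deg(h)}{d^2}\Vol_N(\sigma_N).
$$
The same formula relates $\iota\circ\sigma$ to $\iota\circ\sigma_N$, and the lemma follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:Soma}, $M$ has a hyperbolic piece $N_1$. If it has cusps, then (a) is Lemma~\ref{lem:mixed}. Otherwise $N_1$ is a closed hyperbolic summand of $M$. Volumes are multiplied by the degree under a covering, so Lemma~\ref{lem:lattice} for $\Gamma=\pi_1(N_1)$ proves (a) for $N_1$. Pulling back by a map $M\to N_1$ of degree one proves (a) for $M$. Assertion (b) follows from Proposition~\ref{prop:obstruction} with $f=\Id$.
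\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattices}]
The first assertion follows from Lemma~\ref{lem:lattice} and Proposition~\ref{prop:obstruction}.

For the second one, take a cocompact arithmetic lattice of simplest type in $\operatorname{SO}(d,1)$. It contains the group of a closed, oriented, totally geodesic three-manifold $M$. By Bergeron, Haglund and Wise~\cite{BHW}, after replacing $M$ by a finite covering there is a torsion-free subgroup $\Gamma$ of finite index in the lattice that contains $\pi_1(M)$ and retracts onto it. Compose the retraction with the asymptotic representation of Theorem~\ref{thm:main}(a), and apply Proposition~\ref{prop:obstruction} to the inclusion $f\colon\pi_1(M)\to\Gamma$.
\end{proof}

\section{From symmetric powers to finite quotients}\label{sec:deformation}

In this section $M$ is a cusped hyperbolic manifold and $\Gamma=\pi_1(M)=\langle S\mid R\rangle$, where the presentation complex $X$ is aspherical. Let $L$ be the sum of the lengths of the relators. The idea of killing an obstruction group by allowing a little extra monodromy is borrowed from the deformation theory of Galois representations, in particular from Ramakrishna~\cite{Ra}.

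\subsection{Congruence quotients}
We may assume that the lift $\rho_0$ of the holonomy has entries in a number field $K$. For infinitely many odd primes $p$ there is an embedding $K\subset\QQ_p$ under which $\rho_0$ takes values in $\SL_2(\ZZ_p)$. For each of them we fix an isomorphism $\Qbar_p\cong\CC$ that is the identity on $K$.

Let $G=G_p$ be the image of $\Gamma$ in $\PSL_2(\FF_p)$, and let $X_p\to X$ be the corresponding covering. Its edges are labeled $(g,s)$, from $g$ to $gs$, and its two-cells are labeled $(g,r)$, with $g\in G$, $s\in S$ and $r\in R$.

\begin{lemma}\label{lem:betti}
As $p\to\infty$, we have $\dim H_2(X_p;\FF_p)=o(|G|)$.
\end{lemma}

\begin{proof}
Each nontrivial element of $\Gamma$ survives in $G_p$ for large $p$, and the $L^2$-Betti numbers of $M$ vanish~\cite{LL}. By the approximation theorem~\cite{Lu,ES}, $\dim H_2(X_p;\QQ)=o(|G|)$.

Suppose that the boundary matrix $\partial_2$ of $X_p$ has rank $q$ over $\QQ$ and rank $q-e$ over $\FF_p$. Then $p^e$ divides all its minors of order $q$. Every column has norm at most $L$, so these minors are bounded by $L^q$. As one of them is nonzero, $e\le|R|\,|G|\log L/\log p=o(|G|)$.
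\end{proof}

\begin{lemma}\label{lem:cochain}
Given $\varepsilon>0$, for large $p$ there is a real $1$-cochain $\xi$ on $X_p$ such that the support $\Sigma$ of $d\xi$ has at most $\varepsilon|G|$ cells, and the complex $X_p\setminus\Sigma$, obtained by removing these open two-cells, satisfies
$$
H^2(X_p\setminus\Sigma;\FF_p)=0 .
$$
\end{lemma}

\begin{proof}
Let $h=\dim H_2(X_p;\FF_p)$. Choose a set $\Sigma_0$ of $h$ two-cells such that a two-cycle modulo $p$ is determined by its coefficients on $\Sigma_0$.

As $X$ is aspherical, every two-cell of its universal covering has nonzero boundary chain. The same holds in $X_p$ for large $p$. For each cell of $\Sigma_0$ choose an edge with nonzero coefficient in its boundary, and let $\xi$ be a generic real cochain supported on these edges. Then $\Sigma\supset\Sigma_0$, so $X_p\setminus\Sigma$ has no nonzero two-cycle modulo $p$. Each edge lies in at most $L$ cells, so $|\Sigma|\le Lh$, and we conclude by Lemma~\ref{lem:betti}.
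\end{proof}

From now on we fix $\varepsilon$, $p$ and $\xi$ as in Lemma~\ref{lem:cochain}. For $a\ge1$, let $\lambda$ be the sum of $a$ copies of the regular representation of $G$. It has dimension $N=a|G|$, and it acts on a basis $e_{g,i}$, with $g\in G$ and $1\le i\le a$, by $\lambda(u)e_{g,i}=e_{gu^{-1},i}$.

\begin{lemma}\label{lem:congruence}
There is a constant $c$ such that, for every odd multiple $n$ of $p$, there exist $a\ge1$ and a representation $\tau$ of $G$ over $\ZZ_p$, of dimension at most $c$, such that a $\GL_N(\ZZ_p)$-conjugate of $\rho_n\oplus\tau$ is congruent to $\lambda$ modulo $p$.
\end{lemma}

\begin{proof}
View $V_n=\Sym^{n-1}(\FF_p^2)$ as the space of polynomials in $x$ of degree less than $n$. A generator $u$ of a Sylow $p$-subgroup of $\SL_2(\FF_p)$ acts by $x\mapsto x+1$. The subspace $V_p$ is free of rank one over $\FF_p[\langle u\rangle]$, because $(u-1)^{p-1}x^{p-1}=(p-1)!\neq0$. As $x^p-x$ is invariant and
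$$
V_n=\bigoplus_{0\le j<n/p}(x^p-x)^j\,V_p,
$$
the module $V_n$ is free over the Sylow subgroup. Hence it is projective over $\SL_2(\FF_p)$. Since $n$ is odd, the center acts trivially, and $V_n$ is a projective $\FF_p[G]$-module.

The Brauer character of $V_n$ at a nontrivial $p$-regular element of $G$ equals $(\zeta^n-\zeta^{-n})/(\zeta-\zeta^{-1})$, for a root of unity $\zeta\neq\pm1$. So it differs from $n/|G|$ times the regular character by a function that is bounded independently of $n$. The multiplicities of the indecomposable summands of a projective module are linear functions of its Brauer character. Therefore there is a projective module $Q$, of dimension bounded independently of $n$, such that $V_n\oplus Q$ is free. Projective modules lift to $\ZZ_p[G]$ (see~\cite[Part~III]{Se} for these facts), and we take for $\tau$ a lift of $Q$.
\end{proof}

\subsection{A smooth variety of $\varepsilon$-representations}
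For $r\in R$, let $U_r\subset V=\CC^N$ be spanned by the $e_{g,i}$ with $(g,r)\in\Sigma$. Then $\dim U_r\le\varepsilon N$. Let
$$
\Psi\colon\GL_N(\CC)^S\to\bigoplus_{r\in R}\Hom(V,V/U_r)
$$
send $\sigma$ to the maps $\sigma(r)-\Id$ followed by the projections. It is defined over $\ZZ$, and its zero set consists of $\varepsilon$-representations.

\begin{lemma}\label{lem:smooth}
The differential of $\Psi$ at $\lambda$ is surjective modulo $p$, hence also over $\CC$.
\end{lemma}

\begin{proof}
Write a tangent vector as $\sigma(w)=(\Id+tD_w)\lambda(w)$, with $t^2=0$ and $w\in F(S)$. Then $D_{uw}=D_u+\lambda(u)D_w\lambda(u)^{-1}$. Fix $b\in G$ and indices $i,j$, and let $\eta(g,w)$ be the entry of $D_w$ in row $(g,i)$ and column $(bg,j)$. The previous relation reads
$$
\eta(g,uw)=\eta(g,u)+\eta(gu,w).
$$
Thus $\eta(g,r)$ is the value on the cell $(g,r)$ of the coboundary of the $1$-cochain $(g,s)\mapsto\eta(g,s)$. Projecting to $V/U_r$ discards exactly the cells of $\Sigma$. So $d\Psi_\lambda$ is the direct sum, over all $(b,i,j)$, of copies of the coboundary
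$$
C^1(X_p\setminus\Sigma)\to C^2(X_p\setminus\Sigma),
$$
which is onto modulo $p$ by Lemma~\ref{lem:cochain}.
\end{proof}

In particular $\lambda$ is a smooth point of $\Psi^{-1}(0)$. Let $Y_0$ be the unique irreducible component that contains it.

\begin{lemma}\label{lem:disc}
Every $\ZZ_p$-point of $\Psi^{-1}(0)$ that is congruent to $\lambda$ modulo $p$ lies in $Y_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:smooth} and Hensel's lemma, these points are the image of a polydisc $(p\ZZ_p)^e$ under a map given by power series with coefficients in $\ZZ_p$. A polynomial over $\Qbar_p$ vanishes on this image if and only if its composition with the power series is zero. The ring of power series is a domain, so the Zariski closure of the image is irreducible. It contains $\lambda$, hence it is contained in $Y_0$.
\end{proof}

\subsection{Unitary points}

\begin{proof}[Proof of Theorem~\ref{thm:deformation}]
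Let $n$ be an odd multiple of $p$, and take $a$ and $\tau$ from Lemma~\ref{lem:congruence}. By Lemma~\ref{lem:disc}, a conjugate of $\rho_n\oplus\tau$ lies in $Y_0$.

For $t\in\RR$, let $\lambda_t(s)$ be $\lambda(s)$ multiplied on the left by the diagonal matrix with entry $\exp(\sqrt{-1}\,t\,\xi(g,s))$ at $(g,i)$. Then $\lambda_t$ is unitary, and $\lambda_t(r)$ is diagonal with entries $\exp(\sqrt{-1}\,t\,d\xi(g,r))$. So, for small $t\neq0$:
\begin{itemize}
\item the image of $\lambda_t(r)-\Id$ is exactly $U_r$;
\item $\lambda_t\in Y_0$, and $d\Psi$ is surjective at $\lambda_t$.
\end{itemize}

Now consider
$$
Z=\{\sigma\in\GL_N(\CC)^S\mid\rk(\sigma(r)-\Id)\le\dim U_r\ \text{ for all }r\in R\}\supset Y_0 .
$$
The variety of matrices of rank at most $\dim U_r$ is smooth at $\lambda_t(r)-\Id$, and its tangent space there contains $\Hom(V,U_r)$. As $d\Psi$ is surjective, the map $\sigma\mapsto(\sigma(r)-\Id)_{r\in R}$ is transverse at $\lambda_t$ to the product of these varieties. Hence $Z$ is smooth at $\lambda_t$.

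Let $Y$ be an irreducible component of $Z$ that contains $Y_0$. It consists of $\varepsilon$-representations and contains $\lambda$. It is invariant under conjugation, because $\GL_N(\CC)$ is connected, so it contains $\rho_n\oplus\tau$. This proves (a) and (b).

The antiholomorphic involution $g\mapsto(g^*)^{-1}$ of $\GL_N(\CC)$ is an automorphism that preserves $\rk(g-\Id)$, so it acts on $Z$. Its fixed points are the unitary points. Near the smooth fixed point $\lambda_t$, the sets $Z$ and $Y$ coincide, and the fixed points form a totally real submanifold of real dimension $\dim_\CC Y$. Every nonempty open subset of this submanifold is Zariski dense in $Y$. As $t$ is arbitrarily small, this proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unitary}]
Apply the theorem with $\varepsilon=1/k$, and with $n=n_k\ge k$ so large that $\dim\tau_k\le n_k/k$. We get varieties $Y_k$. They are defined over $\Qbar$, being components of varieties defined over $\QQ$. By Lemma~\ref{lem:properties}(c) and (d), the sequence $\varrho_k=\rho_{n_k}\oplus\tau_k$ has volume $\vol(M)$. Let $N_k$ be the dimension of $\varrho_k$.

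We choose points $\sigma_k,\sigma_k'\in Y_k$ by induction, so that:
\begin{itemize}
\item $\sigma_k$ is unitary, within $1/k$ of $\lambda$, and generic over the field generated by $\Qbar$ and the entries of $\sigma_1,\dots,\sigma_{k-1}$;
\item $\sigma_k'$ is generic over the field generated by $\Qbar$ and the entries of $\sigma_1',\dots,\sigma_{k-1}'$, and the pullbacks of $\beta_{\nu_{N_k}}$ by $\sigma_k'$ and by $\varrho_k$ differ by at most $1/k$ on all quadruples of words of length at most $k$.
\end{itemize}
Both choices are possible by Baire's theorem. Only countably many proper subvarieties have to be avoided, each one is nowhere dense both in $Y_k$ and in the totally real submanifold above, and $\beta_{\nu_{N_k}}$ is continuous.

By genericity, $\sigma_k\mapsto\sigma_k'$ defines an isomorphism over $\Qbar$ between two countable subfields of $\CC$. Extend it to $\iota\in\Aut(\CC/\Qbar)$. Then $\iota\circ\sigma=(\sigma_k')$ and $(\varrho_k)$ pull back $\lim_\omega\beta_{\nu_{N_k}}$ to the same cocycle on $\Gamma$, so they have the same volume.
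\end{proof}

\appendix

\section{Review on bounded classes}\label{app}

A bounded class of $\pi_1(M)$ determines a class in the bounded singular cohomology of $M$, naturally and with the same norm. A space whose components have amenable fundamental groups has no bounded cohomology in positive degrees. Both facts are due to Gromov~\cite{Gr}. In this appendix we also allow spheres in $\partial M$.

Let $c$ be a bounded singular $3$-cocycle on $M$. Choose a bounded $2$-cochain $b$ on $\partial M$ with $db=c|_{\partial M}$, and a relative fundamental cycle $z$. Set
$$
\langle c,[M]\rangle=c(z)-b(\partial z).
$$
Two choices of $b$ differ by a coboundary, which vanishes on $\partial z$. Two choices of $z$ differ by a boundary plus a chain in $\partial M$, and neither contributes. If $c$ is replaced by $c+da$, then $b$ can be replaced by $b+a|_{\partial M}$. So the result depends only on the bounded class of $c$. It is the evaluation used in~\cite{BBI}, through the isomorphism $H^3_b(M,\partial M)\cong H^3_b(M)$.

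\begin{lemma}\label{lem:app}
\begin{enumerate}[(a)]
\item We have $|\langle c,[M]\rangle|\le\|c\|_\infty\,\|M\|$.
\item If disjoint spheres and tori cut $M$ into pieces $M_1,\dots,M_l$, then
$$
\langle c,[M]\rangle=\sum_{i=1}^l\langle c|_{M_i},[M_i]\rangle .
$$
\item If $c_k$ are uniformly bounded cocycles and $c=\lim_\omega c_k$ pointwise, for any ultrafilter $\omega$, then $\langle c,[M]\rangle=\lim_\omega\langle c_k,[M]\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The isomorphism $H^3_b(M,\partial M)\cong H^3_b(M)$ is isometric~\cite{BBFIPP}.

(b) Use a triangulation of $M$ that contains the cutting surfaces, and the same primitive $b$ on both sides of each of them. The corresponding boundary terms cancel.

(c) The coboundary maps the bounded $2$-cochains on $\partial M$ onto the bounded $3$-cocycles. By the open mapping theorem, the primitives $b_k$ can be chosen uniformly bounded. Then $\lim_\omega b_k$ is a primitive of $c|_{\partial M}$, and we pass to the limit in the definition.
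\end{proof}

\end{document}
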